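\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{remark}[thm]{REMARK}

\newcommand{\G}{\Gamma}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mH}{{\mathbb H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fG}{{\mathfrak G}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\bI}{{\bf I}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Towers of hyperbolic homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite towers of finite coverings in which every level is a closed hyperbolic integral homology $3$-sphere. Such a tower exists over some representative of each homology cobordism class. The commensurability class of its base contains exponentially many homology spheres, when counted by volume. These manifolds have a uniform spectral gap for coexact $1$-forms and satisfy a uniform linear isoperimetric inequality for $1$-cycles, so neither property forces a hyperbolic $3$-manifold of large volume to have torsion in its homology. The towers come from group chains whose terms are generated by finite subgroups, all of which escape into the discriminant group in the limit. The resulting manifolds are shaped like trees. We show that this is true of every family of homology spheres with a uniform linear isoperimetric inequality.
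\end{abstract}


\maketitle

\section{Introduction}\label{sec-intro}

A \emph{homology sphere} is a closed oriented $3$-manifold $M$ with $H_1(M;\mZ)=0$, and a \emph{rational homology sphere} is one for which this group is finite. A \emph{tower} over $M_0$ is an infinite sequence
\begin{equation}\label{eq-tower}
\cdots \longrightarrow M_2 \longrightarrow M_1 \longrightarrow M_0
\end{equation}
of finite coverings of connected manifolds, each of degree greater than one. The tower is \emph{cofinal} if the groups $\pi_1(M_\ell)$ have trivial intersection.

The homology of a hyperbolic $3$-manifold tends to grow in finite coverings, and it is a basic problem to decide how small it can remain. With rational coefficients, it can remain zero. Towers of hyperbolic rational homology spheres were constructed by Baker, Boileau and Wang \cite{BBW}, and cofinal ones by Calegari and Dunfield \cite{CD} and by Boston and Ellenberg \cite{BE}. With integer coefficients the expectation is different. Bergeron and Venkatesh \cite{BV} conjectured that torsion grows exponentially in cofinal congruence towers, and it is an open question whether there are infinitely many arithmetic homology spheres; see the survey \cite{Bergeron}.

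Two constructions show that torsion can be absent. Brock and Dunfield \cite{BD} found homology spheres which converge to $\mH^3$ in the sense of Benjamini and Schramm, but these are not obtained as coverings of one manifold. Guo \cite{Guo} recently found cofinal towers of hyperbolic link complements, whose homology is torsion-free but has growing rank. To our knowledge, the integral version of the problem has remained open.

\begin{prob}\label{prob-main}
Is there a tower of hyperbolic homology spheres? Can infinitely many hyperbolic homology spheres even be commensurable?
\end{prob}

Our first result answers both questions. Let $\bI \cong {\bf SL}_2(\mZ/5\mZ)$ denote the binary icosahedral group, which is perfect of order $120$.

\begin{thm}\label{thm-tower}
Let $Y$ be a homology sphere. There exists a closed hyperbolic $3$-manifold $M = M_0$, homology cobordant to $Y$, with the following properties.
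\begin{enumerate}
\item There is a tower \eqref{eq-tower} in which every $M_\ell$ is a homology sphere, and every map $M_{\ell+1}\to M_\ell$ is a regular covering with deck group $\bI$.
\item There is $c>0$ such that, for every $k \geq 1$, the manifold $M$ has at least $c\cdot 119^k/k^2$ pairwise non-isometric coverings of degree $119k+1$ which are homology spheres.
\end{enumerate}
\end{thm}

There is a quantitative form of the problem. Let $\lambda_1^*(M)$ be the least eigenvalue of the Hodge Laplacian on coexact $1$-forms. Answering a question of Lin and Lipnowski, the work of Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} gave hyperbolic rational homology spheres of unbounded volume for which $\lambda_1^*$ stays away from zero. They also showed that such a sequence has unbounded torsion when it converges geometrically to a tame manifold. Zung \cite{Zung} showed that $3$-manifolds which are good expanders in all dimensions have large torsion. These results leave open whether expansion in degree one is by itself enough to force torsion. It is not.

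\begin{thm}\label{thm-gap}
Let $M$ be the manifold constructed for Theorem~\ref{thm-tower}, and fix a triangulation of $M$. There are $\e>0$ and $C>0$ such that all of the coverings $M'$ constructed in that theorem satisfy:
\begin{enumerate}
\item $\lambda_1^*(M') \geq \e$;
\item in the lifted triangulation, each integral $1$-cycle $z$ bounds an integral $2$-chain $w$ with $\|w\|_1\leq C\|z\|_1$.
\end{enumerate}
\end{thm}

Here $\|\cdot\|_p$ is the $\ell^p$-norm of the coefficients of a chain. The coverings in these theorems are assembled from a few kinds of pieces, following the pattern of a finite tree. The next result shows that property (2) leaves no other choice.

\begin{thm}\label{thm-tree}
For each $C>0$ there is $\delta>0$ with the following property. Let $X$ be a triangulated homology sphere in which each integral $1$-cycle $z$ bounds a real $2$-chain $w$ with $\|w\|_1 \leq C\|z\|_1$. Let $a,b$ be vertices, and let $m$ lie on a geodesic from $a$ to $b$ in the $1$-skeleton. Then every edge path from $a$ to $b$ comes within distance $\delta$ of $m$.
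\end{thm}

By the bottleneck criterion of Manning \cite{Manning}, the $1$-skeleton of $X$ is then quasi-isometric to a tree, with constants depending only on $C$.

The deck group of a regular covering between homology spheres is either trivial or $\bI$; see \cite{LS}. A tower of homology spheres is therefore never regular over its base, and one has to work with chains of subgroups which are not normal. Such chains are studied in the work of Dyer, Hurder and Lukina \cite{DHL}. They measure the failure of normality by a compact group, the \emph{discriminant}. Building on ideas of Lenstra (see \cite{FO}) and Lubotzky \cite{Lubotzky}, they construct chains with trivial intersection whose discriminant contains prescribed finite groups. Thus a finite group can influence every term of a chain, and yet leave no trace in the intersection.

A similar phenomenon occurs here. In our chains, each term is \emph{generated} by copies of $\bI$. This makes every term perfect, and the chain is arranged so that the copies of $\bI$ survive only in the discriminant.

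Section~\ref{sec-chains} recalls the discriminant, and Section~\ref{sec-perfect} constructs the chains in the free product $\bI * \bI$. Section~\ref{sec-hyperbolic} transfers them to a hyperbolic manifold and proves Theorem~\ref{thm-tower}. The transfer step is not new: it is a form of the homology cobordism constructions of Myers \cite{Myers}, Kawauchi \cite{Kawauchi} and Ruberman \cite{Ruberman}. Theorems~\ref{thm-gap} and \ref{thm-tree} are proved in Sections~\ref{sec-filling} and \ref{sec-trees}.

Our towers are not cofinal, and our manifolds are not arithmetic. We do not settle either of these cases, which are listed as open problems in Section~\ref{subsec-open}.

\section{Group chains and discriminants}\label{sec-chains}

We recall the notions from \cite{DHL} that are needed. A \emph{group chain} in a finitely generated group $\G$ is a descending sequence $\G=H_0\supset H_1\supset\cdots$ of subgroups of finite index, and its \emph{kernel} is $\bigcap_\ell H_\ell$. The group $\G$ acts minimally and equicontinuously on
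$$\fX=\lim_{\longleftarrow}\ \G/H_\ell \ ,$$
and the kernel is the stabilizer of the basepoint $x=(eH_\ell)$.

The \emph{Ellis group} $\fG$ is the closure of the image of $\G$ in ${\rm Homeo}(\fX)$. It is profinite and acts transitively on $\fX$. The \emph{discriminant} $\cD\subset \fG$ is the stabilizer of $x$. It is trivial when all the $H_\ell$ are normal in $\G$. The following observation is the way in which finite groups will enter the discriminant.

\begin{lemma}\label{lem-escape}
Suppose that the chain $\{H_\ell\}$ has trivial kernel, and that $F\subset \G$ is a finite subgroup which has a conjugate in each $H_\ell$. Then $\G$ embeds in $\fG$, we have $\G\cap\cD=\{e\}$, and $\cD$ contains a conjugate of $F$.
\end{lemma}

\begin{proof}
The first two claims hold because $x$ has trivial stabilizer in $\G$. The fixed sets of $F$ in the spaces $\G/H_\ell$ form an inverse system of non-empty finite sets, so $F$ fixes a point $y\in\fX$. Choose $g\in\fG$ with $y=gx$. Then $g^{-1}Fg\subset\cD$.
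\end{proof}

\section{Perfect subgroups of a free product}\label{sec-perfect}

From now on, $\G=\bI_1*\bI_2$ is the free product of two copies of $\bI$. In this section we list its perfect subgroups of finite index, and arrange some of them into a chain.

\subsection{The tree model}

Let $T$ be the Bass--Serre tree of $\G$; see \cite{Serre}. Its edges are the elements $g\in\G$, and the edge $g$ joins the vertices $g\bI_1$ and $g\bI_2$. Each vertex has valence $120$. For the left action of $\G$, edge stabilizers are trivial and vertex stabilizers are isomorphic to $\bI$.

\begin{defn}
A finite subtree $S\subset T$ is \emph{full} if it contains the edge $e$, and each of its vertices has valence $1$ or $120$ in $S$. We call these vertices \emph{leaves} and \emph{interior vertices}, respectively.
\end{defn}

For a subgroup $H\subset\G$, call a vertex \emph{free} if its stabilizer in $H$ is trivial. Let $S(H)$ be the subtree which is grown from the edge $e$ by repeatedly adding all of the edges at each free vertex already reached. Note that
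\begin{equation}\label{eq-monotone}
H'\subset H \quad\Longrightarrow\quad S(H)\subset S(H') \ .
\end{equation}

\begin{prop}\label{prop-perfect}
The map $H\mapsto S(H)$ is a bijection from the perfect subgroups of finite index in $\G$ to the full subtrees of $T$. For such a subgroup $H$:
\begin{enumerate}
\item $S(H)$ projects isomorphically onto $H\backslash T$;
\item $H$ is the free product of the $\G$-stabilizers of the leaves of $S(H)$;
\item if $S(H)$ has $k$ interior vertices, then $[\G:H]=119k+1$.
\end{enumerate}
\end{prop}

\begin{proof}
A subgroup $H$ of finite index is the free product of the fundamental group of the graph $H\backslash T$ and of its vertex groups. So $H$ is perfect exactly when this graph is a tree and the vertex groups are perfect. Proper subgroups of $\bI$ are solvable, so a perfect vertex group is trivial or is the whole stabilizer in $\G$.

Let $H$ be perfect. At a free vertex, both $S(H)$ and $H\backslash T$ have valence $120$, and at any other vertex of $S(H)$ both have valence $1$. Hence $S(H)\to H\backslash T$ is a covering of a tree, and so is an isomorphism. This proves (1) and (2), and (2) shows that $S(H)$ determines $H$. The index of $H$ is the number of edges of $S(H)$, which gives (3).

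Conversely, let $S$ be full. Define a right action of $\bI_i$ on the set of edges of $S$ by
$$g\cdot a=\begin{cases} ga & \text{if } g\bI_i \text{ is an interior vertex of } S,\\ g & \text{if } g\bI_i \text{ is a leaf of } S.\end{cases}$$
Together these give a right action of $\G$. If $g$ is an edge of $S$, then its reduced word describes a path through interior vertices, so $e\cdot g=g$. Thus the action is transitive. Let $H$ be the stabilizer of $e$. The orbits of $\bI_1$ and $\bI_2$ correspond to the vertices of $S$, so $S$ projects isomorphically onto $H\backslash T$. The vertex groups are trivial at interior vertices and isomorphic to $\bI$ at leaves. Hence $H$ is perfect and $S(H)=S$.
\end{proof}

A full subtree consists of two rooted trees, one at each end of $e$, in which every interior vertex has $119$ labeled children. Let $B(t)=1+tB(t)^{119}$ be the generating function for one such tree. By Lagrange inversion, the number of perfect subgroups of index $119k+1$ is
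\begin{equation}\label{eq-count}
a_k=[t^k]\,B(t)^2=\frac{2}{119k+2}\binom{119k+2}{k}\ \geq\ \frac{2\cdot 119^k}{119k+2}\ .
\end{equation}

\subsection{A chain generated by finite groups}

\begin{prop}\label{prop-chain}
There is a chain $\G=H_0\supset H_1\supset\cdots$ of perfect subgroups with trivial kernel, such that $H_{\ell+1}$ is normal in $H_\ell$ with quotient $\bI$. For every $n\geq 0$, the discriminant of the truncated chain $\{H_\ell\}_{\ell\geq n}$ contains a copy of $\bI$.
\end{prop}

\begin{proof}
Suppose that $H_\ell$ has been defined. Choose a leaf $v$ of $S(H_\ell)$ as close as possible to $e$. By Proposition~\ref{prop-perfect}(2), there is a retraction of $H_\ell$ onto the stabilizer of $v$ which kills the stabilizers of the other leaves. Let $H_{\ell+1}$ be its kernel. This kernel is generated by conjugates of those other stabilizers, so it is perfect.

The vertex $v$ is free for $H_{\ell+1}$, so by \eqref{eq-monotone} it is an interior vertex of $S(H_j)$ for all $j>\ell$. Only finitely many vertices lie within a given distance of $e$, so the trees $S(H_\ell)$ exhaust $T$. The edges of $S(H_\ell)$ lie in distinct $H_\ell$-orbits. Thus an element $g\neq e$ is not in $H_\ell$ once the edge $g$ belongs to $S(H_\ell)$, and the kernel is trivial.

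Now fix $n$. For $\ell\geq n$, the group $H_\ell$ contains a vertex stabilizer isomorphic to $\bI$. This stabilizer is conjugate in $H_n$ to one of the finitely many free factors of $H_n$ given by Proposition~\ref{prop-perfect}(2). One factor occurs for infinitely many $\ell$, and so it has a conjugate in every $H_\ell$. Apply Lemma~\ref{lem-escape} to the group $H_n$.
\end{proof}

\section{Hyperbolic models}\label{sec-hyperbolic}

The group $\G$ is the fundamental group of a connected sum of two Poincar\'e spheres. We replace this reducible manifold by a hyperbolic one, without changing the homology of any covering.

\subsection{Surgery along a concordance}

We use the following result.

\begin{thm}[Myers \cite{Myers}]\label{thm-myers}
Every knot in a closed connected oriented $3$-manifold $N$ is smoothly concordant, in $N\times[0,1]$, to a knot whose complement has a complete hyperbolic metric of finite volume.
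\end{thm}

Versions of the next statement appear in \cite{Kawauchi,Ruberman}. We include a proof of the form that is needed.

\begin{prop}\label{prop-model}
Let $N$ be a closed connected oriented $3$-manifold, and let $\pi=\pi_1(N)$. There exist a closed non-arithmetic hyperbolic $3$-manifold $M$, a cobordism $Z$ from $N$ to $M$, and a homomorphism $\pi_1(Z)\to\pi$ which restricts to an isomorphism on $\pi_1(N)$, such that
\begin{equation}\label{eq-acyclic}
H_*(Z,N;\mZ\pi)=H_*(Z,M;\mZ\pi)=0 \ .
\end{equation}
\end{prop}

\begin{proof}
Let $U$ be an unknot in a ball in $N$. By Theorem~\ref{thm-myers}, there is an annulus $A\subset N\times[0,1]$ from $U$ to a knot $K$ with hyperbolic complement. Identify a tubular neighborhood of $A$ with $S^1\times D^2\times[0,1]$, so that the longitude $\lambda$ at the bottom is the Seifert longitude of $U$. Let $\mu$ be the meridian. Let $E$ be the exterior of $A$, with ends $E_0$ and $E_1$.

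Form $Z$ from $E$ by gluing back the product of a solid torus with $[0,1]$ along the slope $\mu+q\lambda$. The bottom of $Z$ is again $N$, as the surgery there replaces a ball by a ball. The top is a Dehn filling $M$ of the exterior of $K$. For large $q$ it is hyperbolic \cite{Thurston}. These fillings have bounded volume, and their shortest geodesics tend to zero in length. There are only finitely many arithmetic $3$-manifolds of bounded volume \cite{Borel}, so $M$ is non-arithmetic for large $q$.

The map $\pi_1(E)\to\pi_1(N\times[0,1])=\pi$ kills both $\mu$ and $\lambda$, and therefore extends to $\pi_1(Z)$. The neighborhood of $A$, its lateral boundary, and the piece glued back are all products with $[0,1]$. So they have no homology relative to either end, for any coefficients. For $i=0,1$, the Mayer--Vietoris sequence of $N\times[0,1]$ gives $H_*(E,E_i;\mZ\pi)=0$. The Mayer--Vietoris sequence of $Z$ then gives \eqref{eq-acyclic}.
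\end{proof}

The relative chain complexes in \eqref{eq-acyclic} are bounded, free and acyclic, hence contractible. Thus the chain complexes of $M$ and $N$ over $\mZ\pi$ are chain homotopy equivalent. In degree zero, this shows that $\pi_1(M)\to\pi$ is onto.

\subsection{Proof of Theorem~\ref{thm-tower}}\label{subsec-proof}

Let $P=S^3/\bI$ be the Poincar\'e sphere, and set
$$N=Y\,\#\,P\,\#\,(-P) \ .$$
Then $\pi=\pi_1(Y)*\G$ maps onto $\G$ by killing $\pi_1(Y)$. Let $M$ be given by Proposition~\ref{prop-model}. It is homology cobordant to $N$. Since $P\#(-P)$ bounds a homology ball, $M$ is also homology cobordant to $Y$. Changing coefficients gives a chain homotopy equivalence
\begin{equation}\label{eq-equivalence}
C_*(M;\mZ\G)\ \simeq\ C_*(N;\mZ\G) \ .
\end{equation}

For a subgroup $H\subset\G$ of finite index $n$, let $M_H$ and $N_H$ be the connected coverings of degree $n$ defined by the preimages of $H$. By \eqref{eq-equivalence}, they have the same integral homology. The group $\pi_1(N_H)$ is the free product of $H$ and $n$ copies of the perfect group $\pi_1(Y)$. We conclude that
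\begin{equation}\label{eq-criterion}
M_H \text{ is a homology sphere} \iff H \text{ is perfect.}
\end{equation}
For the chain of Proposition~\ref{prop-chain}, the manifolds $M_\ell=M_{H_\ell}$ now give statement (1).

For statement (2), realize $G=\pi_1(M)$ as a lattice in ${\rm Isom}(\mH^3)$. It is non-arithmetic, so it has finite index $c_0$ in its commensurator \cite{Margulis}. Two subgroups of $G$ of index $n$ which define isometric manifolds are conjugate in the commensurator, and each of them has at most $c_0n$ conjugates there. By \eqref{eq-criterion}, there are at least $a_k/(c_0n)$ isometry classes of homology spheres among the coverings of degree $n=119k+1$. The claim follows from \eqref{eq-count}. \qed

\begin{remark}
{\rm
The chain $\{\pi_1(M_\ell)\}$ has the same Ellis group and discriminant as $\{H_\ell\}$. By Proposition~\ref{prop-chain} and the criterion in \cite{FO,DHL}, the weak solenoid defined by the tower is not homogeneous. Its Molino sequence has a copy of $\bI$ in the fiber, however far the tower is truncated.
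}
\end{remark}

\section{Filling cycles}\label{sec-filling}

In this section we prove Theorem~\ref{thm-gap}, for all of the coverings $M_H$ with $H$ perfect of finite index. Constants denoted by $C$ may change from line to line, but never depend on $H$.

\subsection{The combinatorial estimate}

\begin{prop}\label{prop-fill}
Let $X$ be a finite complex homotopy equivalent to $M$, and let $X_H$ be its covering associated to a perfect subgroup $H \subset \G$ of finite index. Every real $1$-cycle $z$ in $X_H$ bounds a $2$-chain $w$ with $\|w\|_p\leq C\|z\|_p$ for $p=1,2$. If $z$ is integral, then $w$ can be taken to be integral.
\end{prop}

\begin{proof}
We first treat $N_H$. Give $N$ a cell structure with one vertex and one $3$-cell, whose $2$-skeleton is the wedge of spines of $Y$, $P$ and $-P$. Call a component of the preimage in $N_H$ of one of these spines a \emph{piece}. Each piece is a copy of the spine of $Y$, or a connected covering of a spine of $P$. So there are finitely many types of pieces, independently of $H$.

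Distinct pieces meet only in vertices. Let $J$ be the bipartite graph which joins each piece to the vertices that it contains. Then
$$0=H_1(N_H)\cong H_1(J)\oplus\bigoplus_Q H_1(Q) \ ,$$
where $Q$ runs over the pieces. Hence $J$ is a tree, and $H_1(Q)=0$ for each $Q$.

Write a $1$-cycle as $z=\sum_Q z_Q$, with $z_Q$ supported in $Q$. The coefficients of $\partial z_Q$ sum to zero for each $Q$, and they cancel at each vertex. So they form a $1$-cycle in the tree $J$, and therefore vanish. Thus each $z_Q$ is a cycle. For each type of piece, fix a homomorphism from integral $1$-cycles to integral $2$-chains which is a right inverse to $\partial$. Applying these piece by piece defines a linear operator $s$ on the $1$-cycles of $N_H$. It preserves integrality, satisfies $\partial s z=z$, and has $\ell^1$ and $\ell^2$ operator norms at most $C$.

By \eqref{eq-equivalence}, there are $\mZ\G$-linear chain maps
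$$f\colon C_*(X;\mZ\G)\to C_*(N;\mZ\G) \ , \qquad g\colon C_*(N;\mZ\G)\to C_*(X;\mZ\G) \ ,$$
and a $\mZ\G$-linear map $h$ with $1-gf=\partial h+h\partial$. These are fixed matrices over $\mZ\G$. The operators that they induce on the coverings associated to $H$ have $\ell^p$ norms bounded by the sums of the absolute values of their coefficients. For a $1$-cycle $z$ in $X_H$, we have
$$z=gfz+\partial hz=\partial\,(gsfz+hz) \ ,$$
and so we can take $w=gsfz+hz$.
\end{proof}

Taking $X$ to be the given triangulation of $M$ proves Theorem~\ref{thm-gap}(2).

\subsection{The spectral gap}

We pass from chains to forms by the usual \v{C}ech--de Rham argument; compare \cite{Mantuano}. A coexact $1$-form has the least $L^2$-norm among all primitives of its differential. So to prove Theorem~\ref{thm-gap}(1), it suffices to show that every exact $2$-form $\omega$ on $M_H$ has a primitive $\eta$ with $\|\eta\|\leq C\|\omega\|$.

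Fix a finite cover of $M$ by balls so small that all of their non-empty intersections are convex, and fix a subordinate partition of unity. The nerve $\cN$ of this cover is homotopy equivalent to $M$. Lift these data to balls $B_i$ and functions $\rho_i$ on $M_H$, with nerve $\cN_H$. The lifted cover has bounded multiplicity, and its intersections fall into finitely many isometry types.

In the Klein model each intersection is a bounded convex Euclidean domain, and the two metrics on it are bi-Lipschitz equivalent. By the $L^2$ Poincar\'e lemma \cite{IL}, a closed form of positive degree on such a domain has a primitive whose $L^2$-norm is at most $C$ times its own.

Use this to choose $1$-forms $\eta_i$ on $B_i$ with $d\eta_i=\omega$, and then functions $f_{ij}=-f_{ji}$ on $B_i\cap B_j$ with $df_{ij}=\eta_j-\eta_i$. The functions $c_{ijk}=f_{jk}-f_{ik}+f_{ij}$ are constant, and form a $2$-cocycle $c$ on $\cN_H$. The triple intersections have volume bounded below, so
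$$\sum_i\|\eta_i\|^2+\sum_{i,j}\|f_{ij}\|^2+\|c\|_2^2\ \leq\ C\|\omega\|^2 \ .$$

Proposition~\ref{prop-fill}, for $X=\cN$ and $p=2$, says that the non-zero singular values of $\partial\colon C_2(\cN_H)\to C_1(\cN_H)$ are at least $1/C$. The same then holds for its transpose. Since $H^2(\cN_H;\mR)=0$, the cocycle $c$ is the coboundary of a $1$-cochain $b$ with $\|b\|_2\leq C\|c\|_2$.

The functions $f'_{ij}=f_{ij}-b_{ij}$ satisfy the cocycle identity. On $B_i$ set $u_i=\sum_k\rho_kf'_{ki}$, so that $u_j-u_i=f'_{ij}$. Then the forms $\eta_i-du_i$ agree on overlaps, and define a primitive $\eta$ of $\omega$. Finally,
$$du_i=\sum_k\big(f'_{ki}\,d\rho_k+\rho_k(\eta_i-\eta_k)\big) \ ,$$
which gives $\|\eta\|\leq C\|\omega\|$. This completes the proof of Theorem~\ref{thm-gap}. \qed

\section{Homology spheres with linear filling}\label{sec-trees}

We now prove Theorem~\ref{thm-tree}. In this section, $X$ and $C$ are fixed as in its statement, and $d$ is the path metric on the $1$-skeleton with edges of length one. Orient the tetrahedra coherently, so that a $3$-chain is a function on the set of tetrahedra.

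\subsection{Local fillings and thin triangles}

\begin{lemma}\label{lem-local}
Every integral $1$-cycle $z$ bounds an integral $2$-chain supported within distance $C\|z\|_1$ of the support of $z$.
\end{lemma}

\begin{proof}
Let $w$ be a real filling with $\|w\|_1\leq C\|z\|_1$, and let $w_0$ be any integral filling. Since $H_2(X;\mR)=0$, we have $w=w_0+\partial u$ for a real $3$-chain $u$. For $t\in[0,1)$, consider the integral filling $w_t=w_0+\partial\lfloor u+t\rfloor$.

On a triangle $\sigma$, the coefficient $w_t(\sigma)$ is $\lfloor w(\sigma)\rfloor$ or $\lceil w(\sigma)\rceil$, and its mean over $t$ is $w(\sigma)$. So the mean of $\|w_t\|_1$ is $\|w\|_1$, and some $w_t$ involves at most $C\|z\|_1$ triangles. A connected component of its support which misses $z$ carries a cycle, and can be discarded.
\end{proof}

It is well known that linear homological filling implies Gromov hyperbolicity; see \cite{Gersten}. As $X$ is not simply connected and we need a uniform constant, we give the argument.

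\begin{lemma}\label{lem-thin}
Each side of a geodesic triangle in the $1$-skeleton lies within distance $288C$ of the union of the other two sides.
\end{lemma}

\begin{proof}
If $f$ and $g$ are $1$-Lipschitz functions on the $1$-skeleton, then the integral of $f\,dg$ around a $2$-simplex is at most $9/2$ in absolute value. By the filling hypothesis, its integral around a closed path of length $L$ is at most $9CL/2$.

Let $m$ be a point on a geodesic $[p,q]$, and let $\gamma$ be a path from $p$ to $q$ which stays at distance at least $t$ from $m$. Take $f=\max\{0,t-d(m,\cdot)\}$ and $g=d(p,\cdot)$. The integral of $f\,dg$ is $t^2$ along $[p,q]$, and is zero along $\gamma$. Therefore
\begin{equation}\label{eq-detour}
t^2\leq 9C\cdot{\rm length}(\gamma) \ .
\end{equation}

Now let $t$ be the least constant for which all geodesic triangles are $t$-slim, and assume that $t>0$. By compactness, there is a triangle $pqr$ with a point $m\in[p,q]$ at distance exactly $t$ from the other two sides. Choose $p',q'\in[p,q]$ on either side of $m$ at distance $3t$ from it, stopping at $p$ or $q$ if these are closer. Join $p'$ and $q'$ by geodesics to nearest points $p''$ and $q''$ on the other two sides. These geodesics have length at most $t$, and stay at distance at least $t$ from $m$. Also $d(p'',q'')\leq 8t$.

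If $p''$ and $q''$ lie on the same side, join them along it. If not, and $d(p'',r)\leq 10t$, join them along the two sides through $r$.

In the remaining case, let $x\in[p'',r]$ be at distance $10t$ from $p''$. Then $x$ is at least $2t$ from any geodesic $[p'',q'']$, so it is within $t$ of a point $y\in[q'',r]$. We have $d(y,q'')\leq 19t$ and $d(x,m)\geq 6t$. Join $p''$ to $q''$ through $x$ and $y$.

In every case we get a path from $p'$ to $q'$ of length at most $32t$, which stays at distance at least $t$ from $m$. By \eqref{eq-detour}, $t\leq 288C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-tree}}

The argument is modeled on the filling radius estimates of Gromov \cite{Gromov}. Let $\cR$ be the Rips complex whose simplices are the sets of vertices of $X$ of diameter at most $r$. By Lemma~\ref{lem-thin} and the theorem of Rips \cite[III.$\Gamma$.3.23]{BH}, we can choose $r\geq 1$, depending only on $C$, so that $\cR$ is contractible. Note that $X\subset\cR$.

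Define a chain map $g$ from the $2$-skeleton of $\cR$ to $X$, with integer coefficients. On simplices of $X$ it is the identity. Any other edge is sent to a geodesic edge path. Any other triangle is sent to a filling, as in Lemma~\ref{lem-local}, of the image of its boundary. Set
$$\rho=(2+3C)\,r \ , \qquad \delta=3\rho+r \ .$$
For each $3$-simplex $\tau$ of $\cR$, the $2$-cycle $g(\partial\tau)$ is supported within distance $\rho$ of each vertex of $\tau$. It equals $\partial u_\tau$ for an integral $3$-chain $u_\tau$ of $X$, which is unique up to adding a constant.

Suppose that an edge path $\gamma$ from $a$ to $b$ stays at distance more than $\delta$ from $m$. Choose tetrahedra $\alpha\ni a$ and $\beta\ni b$ of $X$, and define
$$\phi(\tau)=u_\tau(\beta)-u_\tau(\alpha) \ .$$
This is a $3$-cocycle on $\cR$, because $g(\partial\partial\sigma)=0$ for every $4$-simplex $\sigma$. On the tetrahedra of $X$, it takes the value $-1$ on $\alpha$, the value $1$ on $\beta$, and zero elsewhere.

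We next locate the support of $\phi$. If a vertex of $X$ is not in the support of $\partial u_\tau$, then $u_\tau$ is constant on the tetrahedra containing it. So if $\phi(\tau)\neq0$, the support of $\partial u_\tau$ meets every edge path from $a$ to $b$. In particular, it contains a vertex $x$ of the given geodesic and a vertex $y$ of $\gamma$. Then $d(x,m)\geq d(y,m)-2\rho>\delta-2\rho$. As $x$ and $m$ lie on a geodesic starting at $a$, each vertex $v$ of $\tau$ satisfies
$$|d(a,v)-d(a,m)|>\delta-3\rho=r \ .$$
The vertices of $\tau$ are within $r$ of each other, so the sign of $d(a,v)-d(a,m)$ is the same for all of them. Call $\tau$ \emph{near} if this sign is negative, and \emph{far} if it is positive.

Any two $3$-faces of a $4$-simplex share a vertex. Hence those faces on which $\phi$ is non-zero are all near or all far. It follows that the cochain $\phi_-$, which equals $\phi$ on near simplices and vanishes elsewhere, is again a cocycle. Since $\alpha$ is near and $\beta$ is far, $\phi_-$ takes the value $-1$ on the fundamental cycle of $X$. This is impossible, as $\cR$ is contractible. \qed

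\subsection{Open problems}\label{subsec-open}

A path can go around the center of a large embedded hyperbolic ball while staying far from it. So by Theorem~\ref{thm-tree}, a tower of hyperbolic homology spheres with a uniform linear isoperimetric inequality is never cofinal. A positive solution of the next problem would therefore need coverings of a different shape.

\begin{prob}
Is there a cofinal tower of hyperbolic homology spheres?
\end{prob}

The only property of $M$ used to construct the tower, apart from hyperbolicity, is the equivalence \eqref{eq-equivalence}. A positive answer to the following would thus give infinitely many arithmetic homology spheres.

\begin{prob}
Is there an arithmetic hyperbolic $3$-manifold $M$, with an epimorphism $\pi_1(M)\to\bI*\bI$, for which \eqref{eq-equivalence} holds?
\end{prob}

Finally, the finite discriminants constructed in \cite{DHL} suggest asking how close to regular a tower of homology spheres can be.

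\begin{prob}
Can a tower of homology spheres have finite discriminant group?
\end{prob}

\end{document}
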